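\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}

\begin{document}
\title{Static potentials and the $n$-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in $3+1$ dimensions, bodies obeying the strong energy condition cannot be in static equilibrium if they are separated by a slab that is wide enough relative to the total mass. No symmetry is assumed, the interiors and mass ratios of the bodies are arbitrary, and black holes are allowed. We also prove that this statement is false in every higher dimension: two disjoint balls of matter obeying the dominant and strong energy conditions can be at rest in a spacetime arbitrarily close to Minkowski space.
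\end{abstract}
\maketitle

In Newtonian gravity, bodies lying on the two sides of a plane cannot be at rest. We show that general relativity has the same property in three space dimensions, and in no higher dimension.

Definitions are collected in Appendix~\ref{app:systems} and the field equations in Appendix~\ref{app:equations}. For a static spacetime $-V^2dt^2+g$ over $M$, we let $B\subset M$ be the union of the support of the matter and the region $\{V\le 1/2\}$, which contains all horizons. The position of $B$ is measured by the harmonic coordinate map $x:M\to\R^3$. This map need not be a diffeomorphism.

\begin{theorem}\label{thm:main}
There are universal constants $c,N>0$ with the following property. Let $(M,g,V)$ be a three-dimensional asymptotically flat static system of mass $m$ satisfying the strong energy condition. Suppose that $x(B)$ misses an open slab of width $d$ and has points on both sides of it. Then
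\[
 m\ \ge\ c\,d\,(d/L)^N,\qquad\text{where } L=\operatorname{diam}x(B).
\]
\end{theorem}

Equivalently, $d\le Cm^\theta L^{1-\theta}$ for a universal $\theta>0$, which we have not tried to optimize. In physical units $m$ is the mass multiplied by Newton's constant and divided by the square of the speed of light. The inequality therefore reduces to the Newtonian theorem as the speed of light tends to infinity.

Beig and Schoen \cite{BS} formulated the \emph{static $n$-body problem} as the conjecture that some energy condition and some separation condition together rule out equilibrium. They proved this when a closed, noncompact, totally geodesic surface avoids the bodies, as happens under a reflection symmetry. Beig, Gibbons and Schoen \cite{BGS} extended that result to higher dimensions and to certain stationary and charged systems. Other results concern particular sources: black holes in vacuum \cite{BM} and perfect fluids \cite{Mu,Ma}. Huang, Martin and Miao \cite{HMM} showed that, on an asymptotically flat manifold with horizon boundary, a global static potential necessarily vanishes on the boundary. Some separation is needed when matter is present, since two elastic bodies whose convex hulls meet can be in equilibrium \cite{BSm,AS}.

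A generic metric has no totally geodesic surface, whereas the separation condition in Theorem~\ref{thm:main} is open. The theorem also makes no weak field assumption inside $B$, where the topology, curvature and redshift are unrestricted.

The result of \cite{BGS} holds in all dimensions, and so does the Newtonian theorem. In contrast, Theorem~\ref{thm:main} depends on both the dimension and the energy condition.

\begin{theorem}\label{thm:example}
Let $n\ge4$. There are disjoint closed balls $K_+,K_-\subset\R^n$ and smooth asymptotically flat static systems $(\R^n,g_\e,V_\e)$, for all small $\e>0$, such that:
\begin{enumerate}
\item the dominant and strong energy conditions hold;
\item the standard coordinates are harmonic, and the support of the matter is $K_+\cup K_-$;
\item $(g_\e,V_\e)\to(\delta,1)$ in $C^2(\R^n)$ and the mass tends to zero as $\e\to0$.
\end{enumerate}
The same is true for $n=3$ if only the dominant energy condition is required.
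\end{theorem}

These two bodies are strictly convex and almost round. They are held apart by the gravitational interaction of their internal stresses. As in Theorem~\ref{thm:main}, the matter is subject to energy conditions and to no particular constitutive law. For comparison, we record an immediate consequence of Theorem~\ref{thm:main}.

\begin{corollary}
Given disjoint compact convex sets $K_+,K_-\subset\R^3$, there is $m_0>0$ such that no asymptotically flat static system with the strong energy condition and mass less than $m_0$ has $x(B)$ contained in $K_+\cup K_-$ and meeting both sets.
\end{corollary}

The main difficulty in Theorem~\ref{thm:main} is that the mass $\mu$ on one side may be smaller than any power of $m$. The attraction has size $\mu m$, so every error must carry a factor $\mu$. Proposition~\ref{prop:linear} supplies this factor. It shows that, seen from outside, a body of mass $\mu$ differs from a regular approximate vacuum by $O(\mu)$. The usual energy argument would give only a square root of the mass.

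\section{Proof of Theorem~\ref{thm:main}}

We use the variables of Appendix~\ref{app:equations}:
\[
 h=V^2g,\qquad U=\log V,\qquad \sigma=\Delta U,\qquad S=\Ric_h-2\,dU\otimes dU .
\]
The strong energy condition reads
\begin{equation}\label{eq:sec}
 \sigma\ge0,\qquad S\ge-2\sigma h .
\end{equation}
In particular $U\le0$. Gradients, Laplacians and integrals on $M$ refer to $h$. We write $\Delta_e$ for the Euclidean Laplacian, $\cN$ for the Newtonian potential with $\Delta_e\cN=\mathrm{id}$, and $A:A'$ for the Euclidean contraction of two matrices. Put $G^{ij}=\langle\nabla x^i,\nabla x^j\rangle$. Since $\Delta x=0$,
\begin{equation}\label{eq:bochner}
 \Delta(\varphi\circ x)=G:\p^2\varphi,\qquad
 \Delta G^{ij}=2\langle\nabla^2x^i,\nabla^2x^j\rangle+2\Ric_h(\nabla x^i,\nabla x^j).
\end{equation}
The $h$-flux of a function $u$ through a surface is $\int V\p_\nu u\,dA_g$. Hence functions of the form $\varphi\circ x$ have no flux through $\p M$. We use this without comment when integrating by parts.

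\subsection{Global estimates}

\begin{lemma}\label{lem:gradient}
We have $G\le e^{-4U}\delta$.
\end{lemma}
\begin{proof}
Let $u=e\cdot x$ for a unit vector $e\in\R^3$. Where $\nabla u\ne0$, put $\nu=\nabla u/|\nabla u|$ and $w=\log|\nabla u|+2U$. As $\nabla^2u$ is trace-free,
$|\nabla^2u|^2-2|\nabla|\nabla u||^2\ge-\frac12\nabla^2u(\nu,\nu)^2$. The Bochner formula and \eqref{eq:sec} give
\[
 \Delta w\ge-\tfrac12(w_\nu-2U_\nu)^2+2U_\nu^2+S(\nu,\nu)+2\sigma\ge 2U_\nu w_\nu-\tfrac12w_\nu^2 .
\]
The function $e^w=V|du|_g$ tends to $1$ at infinity and vanishes on $\p M$ and at the critical points of $u$. By the strong maximum principle, $w\le0$.
\end{proof}

Let $\eta=\min\{1,(U+2)_+\}$. Testing $\Delta U=\sigma$ with $\eta$ and with $(U+2)_+$ gives
\begin{equation}\label{eq:energyU}
 \int_M\big(|\nabla\eta|^2+\eta\sigma\big)=4\pi m,\qquad \int_{\{U>-2\}}|\nabla U|^2\le8\pi m .
\end{equation}
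The next lemma adapts Bartnik's Bochner argument for harmonic coordinates \cite{Ba}.

\begin{lemma}\label{lem:hessian}
We have $\int_M\eta^2|\nabla^2x|^2\le Cm$ for a universal $C$.
\end{lemma}
\begin{proof}
Near infinity $x$ is a chart, in which $G-\delta$ and $U$ decay at a rate $q\in(\frac12,1)$. By \eqref{eq:reduced}, $\Delta_eG=O(|x|^{-2-2q})$. Thus $G=\delta+A|x|^{-1}+O_1(|x|^{-2q})$ for a constant matrix $A$. The vector field \eqref{eq:gauge} vanishes in this chart, which forces $A-\frac12(\tr A)\delta=0$, that is, $A=0$ (compare \cite{KM}). So $\tr G$ has no flux at infinity.

On $\{U\ge-2\}$ the matrix $G$ is bounded, by Lemma~\ref{lem:gradient}. There we have $\Delta\tr G\ge2|\nabla^2x|^2-C\sigma$ and $|\nabla G|\le C|\nabla^2x|$. Multiply the first inequality by $\eta^2$, integrate by parts, and use \eqref{eq:energyU}.
\end{proof}

\subsection{The exterior region}

After a scaling and a Euclidean motion, we may assume that $d=20$ and
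\[
 x(B)\subset\{y\in\R^3:|y|\le L,\ |y_3|\ge10\}.
\]
Let $R=L^2$. Let $K_1(t)$ and $K_2(t)$ be the closed balls of radius $R+t$ centered at $-(R+5)e_3$ and $(R+5)e_3$. Then $x(B)$ lies in $K_1(0)\cup K_2(0)$ and meets both balls, while $K_1(4)$ and $K_2(4)$ are separated by $\{|y_3|<1\}$.

Set $\e=\sqrt m$. From now on, $C$ denotes a constant bounded by a universal multiple of a universal power of $L$. On subsets of $\R^3$, $O(\tau)$ denotes a quantity bounded by $C\tau$ together with the finitely many derivatives that we use. Constants in elliptic estimates on the balls $K_i(t)$, and on the shells between them, are of this type by scaling and covering. To prove the theorem, it suffices to derive a contradiction from the assumption that $C\e$ is small for each of the finitely many constants $C$ below. We make this assumption, and we fix $a=1/100$.

Let $s(y)$ be the distance from $y$ to $K_1(0)\cup K_2(0)$, and let $Y=\{s>1\}$.

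\begin{lemma}\label{lem:exterior}
There is an open set $E\subset M$, containing a neighborhood of infinity, which $x$ maps diffeomorphically onto $Y$. In this chart,
\begin{equation}\label{eq:exterior}
 |\p^k(G-\delta,U)|\le C_k\,\e\, s^{-1/2-k},\qquad k\ge0 .
\end{equation}
\end{lemma}
\begin{proof}
Consider $p\in x^{-1}(Y)$ with $|(G-\delta,U)|\le2a$ at $p$, and write $s=s(x(p))$. Outside $B$ we have $G\le16\delta$, so the ball of radius $s/4$ about $p$ misses $B$. On this ball $\Ric_h=2\,dU\otimes dU\ge0$, and $U$ is harmonic with $|U|\le\log2$. The Cheng--Yau estimate \cite{CY} gives $|\nabla U|\le C/s$ on the ball of radius $s/8$. In dimension three this bounds the full curvature by $C/s^2$.

We pull back by $\exp_p$ to obtain a lower bound for the injectivity radius. Elliptic regularity then gives scale invariant bounds for all covariant derivatives of $dU$ and $dx$. Consequently $|G-\delta|\le3a$ on a ball about $p$ of radius comparable to $s$, and $x$ has a right inverse through $p$ on a Euclidean ball of radius comparable to $s$. In this chart, \eqref{eq:vacuum} can be read as a linear elliptic system for $(G,U)$ with controlled coefficients and no zeroth order term. The $L^2$ norm of $(\p G,\p U)$ is at most $C\e$, by \eqref{eq:energyU} and Lemma~\ref{lem:hessian}. This proves \eqref{eq:exterior} at $p$ for $k\ge1$.

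Define $E=\{p\in x^{-1}(Y):|(G-\delta,U)|\le a\}$. Given $p\in E$, take a horizontal ray from $x(p)$ directed away from the $y_3$-axis. At distance $t$ along it, $s\ge\max\{s(x(p)),t-R\}$. Lift the ray through $p$. As long as $|(G-\delta,U)|\le2a$, the total variation of $(G,U)$ along the lift is at most $C\e s(x(p))^{-1/2}<a$. The entire ray therefore lifts, and the lift tends to infinity in $M$, where $(G,U)\to(\delta,0)$. This proves \eqref{eq:exterior} for $k=0$.

In particular, the inequality defining $E$ is strict on $E$. So $E$ is open and closed in $x^{-1}(Y)$, and $x:E\to Y$ is a proper local diffeomorphism. It is a covering of the connected set $Y$, with a single sheet near infinity.
\end{proof}

We identify $E$ with $Y$ and put $\Sigma_i=\p K_i(3)\subset E$. Removing from $M$ the part of $E$ outside these two spheres leaves a compact manifold with boundary $\Sigma_1\cup\Sigma_2\cup\p M$. We must exclude a passage from $\Sigma_1$ to $\Sigma_2$ within it. This is a Frankel type argument based on Galloway's monotonicity formula \cite{Ga}, which is also the main tool of \cite{HMM}.

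\begin{lemma}\label{lem:boxes}
This compact manifold has two components $\Omega_1,\Omega_2$, with $\Sigma_i\subset\p\Omega_i$. Moreover, $x(\Omega_i)\subset K_i(3)$ and $\Omega_i\cap B\neq\emptyset$.
\end{lemma}
\begin{proof}
Each component contains $\Sigma_1$ or $\Sigma_2$, since $M$ is connected. Suppose that one contains both. In the metric $V^{-2}g$ the boundary $\p M$ is infinitely far away, so there is a shortest geodesic from $\Sigma_1$ to $\Sigma_2$ in this component. The $V^{-2}g$-distance $t_i$ from $\Sigma_i$ is smooth near the interior of the geodesic. Let $H_i=\dv_g(\nabla^gt_i/|dt_i|_g)$. By \eqref{eq:exterior}, $H_i<0$ on $\Sigma_i$, and by \eqref{eq:monotone} it stays negative along the geodesic. At the midpoint $t_1+t_2$ has a minimum, which gives $H_1+H_2\ge0$, a contradiction.

For an affine function $\ell$ with $\ell<0$ on $K_i(3)$, test $\Delta(\ell\circ x)=0$ on $\Omega_i$ with $(\ell\circ x)_+$. This gives $\ell\circ x\le0$, so $x(\Omega_i)\subset K_i(3)$. The last assertion follows because $B\subset\Omega_1\cup\Omega_2$ and $x(B)$ meets both balls.
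\end{proof}

Define $\mu_i$ by $4\pi\mu_i=\int_{\Sigma_i}\p_\nu U$, with $\nu$ pointing out of $\Omega_i$. Then $\mu_1+\mu_2=m$. As in \eqref{eq:energyU},
\begin{equation}\label{eq:mu}
 \int_{\Omega_i}\big(|\nabla\eta|^2+\eta\sigma\big)=4\pi\mu_i .
\end{equation}

\subsection{An estimate that is linear in the mass of one body}

Fix $i$ and drop it from the notation. By the contraction principle, the reduced vacuum system \eqref{eq:vacuum} has a solution
\[
 (G_0,U_0)=(\delta,0)+O(\e)\quad\text{on } K(3),\qquad (G_0,U_0)=(G,U)\quad\text{on }\Sigma .
\]
Let $h_0$ be the metric with inverse $G_0$, and let $Z_0$ be its gauge vector field \eqref{eq:gauge}, which need not vanish. By \eqref{eq:reduced},
\begin{equation}\label{eq:filling}
 \Ric_{h_0}-2\,dU_0\otimes dU_0=-\tfrac12\mathcal L_{Z_0}h_0,\qquad \Delta_{h_0}U_0=Z_0(U_0).
\end{equation}
The Bianchi identity \eqref{eq:bianchi} then gives the homogeneous linear equation
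\begin{equation}\label{eq:Z0}
 \Delta_{h_0}Z_0+\Ric_{h_0}(Z_0)=4Z_0(U_0)\nabla^{h_0}U_0 ,
\end{equation}
whose coefficients differ from those of $\Delta_e$ by $O(\e)$. On $\Omega$ we define
\[
 D=G-G_0\circ x,\qquad v=U-U_0\circ x,\qquad W=(D,v).
\]
Note that $W=0$ on $\Sigma$. Let $f$ be the Euclidean outward normal derivative of $v$ on $\Sigma$, and let $f_-=\max\{-f,0\}$.

\begin{proposition}\label{prop:linear}
We have $\mu>0$. Moreover, $W=O(\mu)$ on the shell $K(3)\setminus K(2)\subset E$, and $Z_0=O(\mu)$ on $K(3)$. With respect to Euclidean area,
\begin{equation}\label{eq:f}
 \int_\Sigma f=4\pi\mu+O(\e\mu),\qquad \int_\Sigma f_-=O(\e\mu).
\end{equation}
\end{proposition}

\begin{proof}
Let $\cG=\{p\in\Omega\setminus\p M:|W|<a\}$. On $\cG$ we have $|G-\delta|\le2a$ and $\eta=1$, and $x$ is a local diffeomorphism. We know nothing about its multiplicity. Set
\[
 \cA=\int_{\cG}\big(|W|+|\nabla W|\big)+\int_{\Omega\setminus\cG}\tr G,\qquad
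 \cE=\int_{\cG}\big(|\nabla W|^2+|S|+\sigma\big),\qquad
 J=\int_\Sigma\p_\nu\tr D .
\]
These quantities are finite. Indeed, $\cG$ stays away from $\p M$, and integrating $\Delta|x|^2=2\tr G$ gives
\begin{equation}\label{eq:volume}
 \vol\cG\le \int_\Omega\tr G\le C .
\end{equation}

On all of $\Omega$ we have $\Delta v=\sigma-G:\p^2U_0$. Since $G:\p^2U_0=D:\p^2U_0$,
\begin{equation}\label{eq:verror}
 \int_\Omega|G:\p^2U_0|\le C\e\cA .
\end{equation}
On $\cG$, use $x$ as a local chart. With $F$ as in \eqref{eq:vacuum} and $F_0$ its value for $(G_0,U_0)$,
\begin{equation}\label{eq:D}
 \Delta D^{ij}=F^{ij}-F_0^{ij}+2S(\nabla x^i,\nabla x^j)-D:\p^2G_0^{ij}.
\end{equation}
As $F$ is quadratic in first derivatives, $|F-F_0|\le C|\nabla W|^2+C\e(|W|+|\nabla W|)$. Hence
\begin{equation}\label{eq:L1}
 \int_{\cG}|\Delta W|\le C\Theta,\qquad\text{where }\Theta=\cE+\e\cA .
\end{equation}

\smallskip
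\noindent\emph{Step 1: $\cE\le C(\mu+|J|+\e\cA)$.}
Test the equation for $v$ with $\min\{2a,(v+a)_+\}$, which equals $a$ on $\Sigma$ and vanishes near $\p M$. We have
\begin{equation}\label{eq:vflux}
 \int_\Sigma\p_\nu v=4\pi\mu-\int_\Omega G:\p^2U_0 .
\end{equation}
Using $\sigma\ge0$ and \eqref{eq:verror}, we obtain $\int_{\{|v|<a\}}|\nabla v|^2\le C(\mu+\e\cA)$.

On $\cG$, the expression $\tr F$ is a quadratic form in $(\p G,\p U)$ bounded below by a positive multiple of $|\p G|^2$. We expand it about $(\p G_0,\p U_0)$. Also, $S+2\sigma h$ is nonnegative and is therefore bounded by its trace. So \eqref{eq:D} gives, for a universal $c_1>0$,
\[
 \Delta\tr D\ge c_1\big(|\nabla D|^2+|S|\big)-C\sigma-C\e\big(|W|+|\nabla W|\big)\quad\text{on }\cG .
\]
On $\{U\ge-2\}$, Lemma~\ref{lem:gradient} bounds $G$ by a universal constant, and $|\nabla D|^2\le C|\nabla^2x|^2+C\e^2\tr G$. Using \eqref{eq:bochner} and \eqref{eq:sec}, and decreasing $c_1$, we get
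\[
 \Delta\tr D\ge c_1|\nabla D|^2-C\sigma-C\e\tr G\quad\text{on }\{U\ge-2\}\setminus\cG .
\]
On the other hand,
\[
 \int_\Omega\eta^2\Delta\tr D\le J+\frac{c_1}2\int_\Omega\eta^2|\nabla D|^2+C\int_\Omega|\nabla\eta|^2 .
\]
Together with \eqref{eq:mu}, these inequalities prove the claim.

\smallskip
\noindent\emph{Step 2: $\cA\le C\cE$.}
We use the truncation method of Boccardo and Gallou\"et \cite{BG}. It requires a Poincar\'e and a Sobolev inequality, and the map $x$ provides both.

If $\theta$ is Lipschitz, vanishes on $\Sigma$ and is constant near $\p M$, then $\Delta|x|^2=2\tr G$ gives $\int\theta^2\tr G=-2\int\theta\,x^j\langle\nabla x^j,\nabla\theta\rangle$. As $|x|\le C$,
\begin{equation}\label{eq:poincare}
 \int_\Omega\theta^2\tr G\le C\int_\Omega|\nabla\theta|^2 .
\end{equation}
If $\theta\ge0$ is Lipschitz with compact support in $\cG\setminus\Sigma$, then $\tilde\theta(y)=\sum_{x(p)=y}\theta(p)$ is a Lipschitz function with compact support in $\R^3$. It satisfies $\sum_{x(p)=y}\theta(p)^{3/2}\le\tilde\theta(y)^{3/2}$ and $\int|\p\tilde\theta|\le C\int|\nabla\theta|$. The Euclidean Sobolev inequality yields
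\begin{equation}\label{eq:sobolev}
 \Big(\int\theta^{3/2}\Big)^{2/3}\le C\int|\nabla\theta| .
\end{equation}

We claim that, for $0<\lambda\le a$,
\begin{equation}\label{eq:trunc}
 \int_{\{|W|<\lambda\}}|\nabla W|^2\le C\lambda\Theta,\qquad \int_{\{|W|\ge\lambda\}}\tr G\le C\Theta/\lambda .
\end{equation}
The first inequality is clear for $\lambda\ge a/2$. For smaller $\lambda$, pair $\Delta W$ with $\zeta(|W|)\Pi_\lambda(W)$ and integrate. Here $\Pi_\lambda$ is the nearest point projection onto the ball of radius $\lambda$, and $\zeta$ is a cutoff equal to $1$ on $[0,a/2]$ and to $0$ on $[a,\infty)$. The derivative of $\Pi_\lambda$ is nonnegative, and is the identity on the ball. The term containing $\zeta'$ is at most $C\lambda\cE$. So \eqref{eq:L1} gives the first inequality. The second follows from \eqref{eq:poincare} with $\theta=\min\{1,|W|/\lambda\}$.

For $\lambda\le a/8$, apply \eqref{eq:sobolev} to the piecewise linear function of $|W|$ that equals $1$ on $[\lambda,a/4]$ and vanishes outside $[\lambda/2,a/2]$. By \eqref{eq:trunc} and the Cauchy--Schwarz inequality, its gradient has $L^1$ norm at most $C\Theta/\lambda$. Recalling \eqref{eq:volume}, we find that $A_\lambda=\{\lambda\le|W|<2\lambda\}$ has volume at most $C\min\{1,(\Theta/\lambda)^{3/2}\}$. This volume is zero if $\Theta=0$. Otherwise,
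\[
 \int_{A_\lambda}\big(|W|+|\nabla W|\big)\le2\lambda\vol A_\lambda+C(\lambda\Theta\vol A_\lambda)^{1/2}
 \le C\Theta\min\big\{(\lambda/\Theta)^{1/2},(\Theta/\lambda)^{1/4}\big\}.
\]
The sum over $\lambda=2^{-j}a$, $j\ge3$, is at most $C\Theta$. By \eqref{eq:trunc}, the contribution of $\{|W|\ge a/4\}$ to $\cA$ is also at most $C\Theta$. Thus $\cA\le C(\cE+\e\cA)$, and we absorb the last term.

\smallskip
\noindent\emph{Step 3: $|J|\le C\e\cA$.}
The shell $K(3)\setminus K(1)\subset E$ lies in $\cG$, and both $(G,U)$ and $(G_0,U_0)$ solve \eqref{eq:vacuum} on it. There $W$ solves a homogeneous linear system whose coefficients differ from those of $\Delta_e$ by $O(\e)$, and $W$ vanishes on the outer boundary. Elliptic estimates give
\begin{equation}\label{eq:shell}
 W=O(\cA),\qquad\Delta_eW=O(\e\cA)\qquad\text{on }K(3)\setminus K(2).
\end{equation}
Put $\bar D=D-\frac12(\tr D)\delta$. The gauge vector field of $G$ vanishes, so \eqref{eq:gauge} gives $Z_0+\dv_e\bar D=O(\e\cA)$ on this shell. In particular the boundary values of $Z_0$ are $O(\cA)$. By \eqref{eq:Z0},
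\begin{equation}\label{eq:Zbound}
 Z_0=O(\cA),\qquad\Delta_eZ_0=O(\e\cA)\qquad\text{on }K(3).
\end{equation}

Fix a smooth radial cutoff $\xi$ that vanishes near $K(2)$ and equals $1$ near $\Sigma$. We regard $\xi W$ as a function on the Euclidean ball $K(3)$. The vector field $X=Z_0+\dv_e(\xi\bar D)$ is $O(\e\cA)$ near $\Sigma$. Since the position vector $y$ is harmonic, Green's formula gives $\int_{K(3)}y\cdot\Delta_eX\,dy=O(\e\cA)$. Using \eqref{eq:Zbound} and integrating by parts, with Euclidean measures and normals, we get
\[
 O(\e\cA)=\int_{K(3)}y\cdot\dv_e\Delta_e(\xi\bar D)\,dy
 =\int_\Sigma(\Delta_e\bar D)(y,\p_r)+\frac12\int_\Sigma\p_r\tr D .
\]
By \eqref{eq:shell}, the right side is $\frac12J+O(\e\cA)$. This proves the claim.

\smallskip
\noindent\emph{Step 4: conclusion.}
Steps 1--3 give $\cA+\cE\le C\mu$. The bounds for $W$ and $Z_0$ follow from \eqref{eq:shell} and \eqref{eq:Zbound}, and the first part of \eqref{eq:f} follows from \eqref{eq:vflux}. Testing the equation for $v$ with $\min\{1,v_+/\lambda\}$ gives
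\[
 \frac1\lambda\int_{\{0<v<\lambda\}}|\nabla v|^2\le\int_\Omega|G:\p^2U_0|\le C\e\mu .
\]
The function $v$ is positive just inside the part of $\Sigma$ where $\p_\nu v<0$. The lower limit of the left side as $\lambda\to0$ is therefore at least $\int_\Sigma(\p_\nu v)_-$. This proves the second part of \eqref{eq:f}.

Finally, $\mu\ge0$ by \eqref{eq:mu}. If $\mu=0$, then $W$, $S$ and $\sigma$ vanish on $\cG$. The nonempty set $\cG$ is then open and closed in $\Omega\setminus\p M$, and hence equals it. So $\Omega$ contains no matter and $V>1/2$ on $\Omega$, contrary to $\Omega\cap B\ne\emptyset$.
\end{proof}

\subsection{The force between the two sides}

We now replace $M$ by a smooth model on $\R^3$. Let $(\hat G,\hat U)$ equal $(G,U)$ outside $K_1(3)\cup K_2(3)$, and equal $(G_0,U_0)+\xi W$ in each of these balls. Let $\hat h$ be the metric with inverse $\hat G$. Write
\[
 \Ric_{\hat h}-2\,d\hat U\otimes d\hat U=S_1+S_2,\qquad \Delta_{\hat h}\hat U=\sigma_1+\sigma_2 ,
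\]
where $S_i,\sigma_i$ have compact support in the interior of $K_i(3)$. The model need not satisfy any energy condition. By \eqref{eq:filling} and Proposition~\ref{prop:linear}, on $K_i(3)$ we have
\[
 S_i=O(\mu_i),\qquad \sigma_i=\Delta_e(\xi v)+O(\e\mu_i)=O(\mu_i).
\]
Let $f_i$ be the function $f$ for the $i$-th side. For a Euclidean harmonic function $\varphi$ near $K_i(3)$, Green's formula gives
\begin{equation}\label{eq:layer}
 \int\sigma_i\varphi\,dy=\int_{\Sigma_i}f_i\varphi+O\Big(\e\mu_i\sup_{K_i(3)}|\varphi|\Big).
\end{equation}
By \eqref{eq:exterior}, $\hat h-\delta$ and $\hat U$ have size $C\e$ in weighted H\"older spaces of decay rate $1/2$. Since $\Delta_e$ is invertible on these spaces,
\begin{equation}\label{eq:newton}
 \hat U=\cN(\sigma_1+\sigma_2)+O(\e m)=O(m).
\end{equation}

The following lemma says that stresses exert no force at leading order. Its proof uses that the Ricci tensor determines the curvature in dimension three.

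\begin{lemma}\label{lem:force}
We have $\int\sigma_2\,\p_3\hat U\,dy=O(\e\mu_2m)$.
\end{lemma}
\begin{proof}
We use the following consequence of the geodesic and Jacobi equations twice. If a metric on a ball is $\delta+O(\tau_1)$ and has curvature $O(\tau_2)$, where $\tau_1,\tau_2\le\e$, then on a slightly smaller ball it has normal coordinates $y+O(\tau_1)$ in which it is $\delta+O(\tau_2)$.

On $K_2(4)$ the Ricci curvature of $\hat h$ is $O(m)$, hence so is its full curvature. We pass to coordinates $y+O(\e)$, on a ball containing a neighborhood of $K_2(3)$ of fixed width, in which $\hat h=\delta+k$ with $k=O(m)$. This changes the integral in the statement by $O(\e\mu_2m)$.

In the new coordinates put $P=S_2-\frac12(\tr_eS_2)\delta$. The Bianchi identity \eqref{eq:bianchi} shows that $\dv_eP=O(\mu_2m)$. Pairing \eqref{eq:bianchi} with $\p_3$ and integrating gives
\begin{equation}\label{eq:balance}
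 4\int\sigma_2\,\p_3\hat U\,dy=\int P:\p_3k\,dy+O(\mu_2m^2).
\end{equation}
Let $k'=-2\cN S_2$. Then $\dv_e(k'-\frac12(\tr_ek')\delta)=O(\mu_2m)$, so the linearized Ricci tensor of $k'$ is $S_2+O(\mu_2m)$. The linearized Ricci tensor of $k$ is $S_2+O(m^2)$. Thus $\delta+k-k'$ has curvature $O(m^2)$. If $y+X$ are its normal coordinates, then $X=O(m)$ and
\[
 k=k'+\mathcal L_X\delta+O(m^2).
\]
We have $\int P:\p_3k'=0$, because $\p_3\cN$ is skew-adjoint and $S_2\mapsto P$ is a constant symmetric map. Also,
$\int P:\p_3\mathcal L_X\delta=-2\int\dv_eP\cdot\p_3X=O(\mu_2m^2)$.
Hence the right side of \eqref{eq:balance} is $O(\mu_2m^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After a reflection we may assume $\mu_1\ge\mu_2$, so that $m\le2\mu_1$. Since $\int\sigma_2\,\p_3\cN\sigma_2=0$, Lemma~\ref{lem:force} and \eqref{eq:newton} give
\[
 \iint\sigma_2(y)\,\sigma_1(y')\,\frac{y_3-y_3'}{|y-y'|^3}\,dy\,dy'=O(\e\mu_1\mu_2).
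\]
The kernel is harmonic in each variable, and it lies between $1/C$ and $1$ on $K_2(3)\times K_1(3)$. By \eqref{eq:layer} and \eqref{eq:f}, the left side equals
\[
 \int_{\Sigma_2}\int_{\Sigma_1}f_2(y)f_1(y')\,\frac{y_3-y_3'}{|y-y'|^3}+O(\e\mu_1\mu_2)
 \ \ge\ \big(C^{-1}-C\e\big)\mu_1\mu_2 .
\]
As $\mu_1\mu_2>0$, this contradicts the smallness of $C\e$. Therefore $m\ge cL^{-N}$ when $d=20$, and the general case follows by scaling.
\end{proof}

\section{Proof of Theorem~\ref{thm:example}}

Let $n\ge3$ and $\kappa=\frac{n-1}{n-2}$. We describe matter by the source $\sigma$ and the stress $P$ of Appendix~\ref{app:equations}, and write $|P|$ for the operator norm. Points of $\R^n$ are $y=(w,z)$ with $w\in\R^{n-1}$. All objects in this section are chosen invariant under the reflections $w_j\mapsto-w_j$.

We first find two plates that repel each other in the linearized theory.

\begin{lemma}\label{lem:plates}
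There are smooth, compactly supported functions $\sigma_\pm$ and divergence-free symmetric tensors $P_\pm$ on $\R^{n-1}$ such that
\begin{equation}\label{eq:lindec}
 |P_\pm|\le\kappa\sigma_\pm-\frac{\tr P_\pm}{n-2}
\end{equation}
and
\[
 I=\int_{\R^{n-1}}\Big(\kappa\sigma_+\sigma_-+P_+:P_--\frac{\tr P_+\tr P_-}{n-2}\Big)<0 .
\]
If $n\ge4$, we can arrange that $\sigma_\pm\ge0$.
\end{lemma}
\begin{proof}
Let $n\ge4$ and write $w=(w_1,w')$. Primes will refer to $\R^{n-2}$. Take a nonzero function $\varphi\ge0$ supported in $[-1,1]$, and a function $\psi$ supported in $\{|w'|\le2\}$ with $\psi=|w'|^2/(2(n-3))$ for $|w'|\le1$. The tensor
\[
 P_+=\varphi(w_1)\big(\p'^2\psi-(\Delta'\psi)\delta'\big)
\]
is divergence-free, and equals $-\varphi\delta'$ for $|w'|\le1$. In that region \eqref{eq:lindec} holds for any $\sigma_+\ge0$. Let $\sigma_+$ be a large multiple of $\varphi(w_1)$ times a cutoff that is supported in $\{\frac12\le|w'|\le\frac52\}$ and equals $1$ on $\{1\le|w'|\le2\}$. Then \eqref{eq:lindec} holds everywhere.

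Next choose nonzero functions $b(w_2)\ge0$ and $\omega(w_3,\dots,w_{n-1})\ge0$ whose product is supported in $\{|w'|\le\frac14\}$. Choose compactly supported $\alpha,\beta$ with $\alpha=1$ on $[-2,2]$ and $\beta''=-b$ on $[-3,3]$. With $A=\alpha(w_1)\beta(w_2)\omega$, let the nonzero components of $P_-$ be
\[
 P_-^{11}=\p_2^2A,\qquad P_-^{22}=\p_1^2A,\qquad P_-^{12}=P_-^{21}=-\p_1\p_2A .
\]
This tensor is divergence-free, and equals $-b\omega\,e_1\otimes e_1$ on $\{|w_1|<2,\ |w'|<3\}$. Its support is thus disjoint from that of $\sigma_+$. Choose $\sigma_-\ge0$ vanishing on the support of $\sigma_+$, and so large on the support of $P_-$ that \eqref{eq:lindec} holds. Then $\sigma_+\sigma_-=0$ and $P_+:P_-=0$, so $I=-\int\varphi b\omega<0$.

For $n=3$, take $P_+=\p^2\psi-(\Delta_e\psi)\delta$ on $\R^2$, where $\psi$ is supported in $\{|w|\le2\}$ and equals $|w|^2/2$ for $|w|\le1$. On the unit disk $P_+=-\delta$, and \eqref{eq:lindec} says that $\sigma_+\ge-\frac12$. We can therefore satisfy \eqref{eq:lindec} with $\sigma_+<0$ near the origin. Take $P_-=0$ and a nonzero $\sigma_-\ge0$ supported where $\sigma_+<0$.
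\end{proof}

Extend $P_\pm$ to $n\times n$ matrices by zero. Multiply $(\sigma_\pm,P_\pm)$ by a nonnegative bump function of $z$, of integral one and supported in $\{\tau\le\pm z\le2\tau\}$, and keep the same notation. The tensors $P_\pm$ remain divergence-free and \eqref{eq:lindec} still holds. Put $S_\pm=P_\pm-\frac{\tr P_\pm}{n-2}\delta$ and
\[
 \Phi=\int_{\R^n}\big(\kappa\sigma_+\,\p_z\cN\sigma_-+P_+:\p_z\cN S_-\big).
\]
For $z>0$, the kernel of $\p_z\cN$ is one half of the Poisson kernel. Hence $\Phi\to I/2$ as $\tau\to0$. We fix $\tau$ with $\Phi<0$.

Choose closed balls $K_\pm\subset\{\pm z>0\}$ centered on the $z$-axis, and strictly smaller concentric balls $K'_\pm$ containing the supports of $(\sigma_\pm,P_\pm)$. Let $\chi_\pm\ge0$ be smooth, radially nonincreasing, and positive exactly in the interior of $K_\pm$. We add dust to the two balls by replacing $\sigma_\pm$ with $\sigma_\pm+t\chi_\pm$. Then $\Phi$ becomes a quadratic polynomial $\Phi(t)$ with positive leading coefficient. Fix $0<t_0<t_1$ with
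\begin{equation}\label{eq:sign}
 \Phi(t_0)<0<\Phi(t_1),
\end{equation}
and put $\sigma^t=\sigma_++\sigma_-+t(\chi_++\chi_-)$.

To correct the stresses without enlarging their supports, we use a standard consequence of Bogovski\u\i's formula.

\begin{lemma}\label{lem:div}
Given a ball $K'$, there is a linear operator $T$ from compactly supported vector fields to symmetric tensors with these properties:
\begin{enumerate}
\item $\dv_eTf=f$ if $f$ is $L^2$-orthogonal to all Euclidean Killing fields;
\item if $f$ is supported in a closed ball containing $K'$, then $Tf$ is supported in that ball;
\item on fields supported in a fixed ball, $T$ is bounded from $L^\infty$ to $C^0$ and from $C^{k,\alpha}$ to $C^{k+1,\alpha}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Bogovski\u\i\ operator $\mathcal B$ based on $K'$ maps functions to vector fields, satisfies $\dv_e\mathcal B\varphi=\varphi$ when $\int\varphi=0$, has the support property (2), and is a pseudodifferential operator of order $-1$; see \cite{CM}. Put $A^{ij}=(\mathcal Bf^i)^j$ and $b^{ijk}=\frac12\big(\mathcal B(A^{ij}-A^{ji})\big)^k$, and define
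\[
 (Tf)^{ij}=\tfrac12(A^{ij}+A^{ji})+\p_k\big(b^{ikj}+b^{jki}\big).
\]
Then $T$ has order $-1$, and (2) and (3) follow. Under the hypothesis of (1) we have $\p_jA^{ij}=f^i$, and $\int A^{ij}=-\int y^jf^i$ is symmetric. Hence $\p_kb^{ijk}=\frac12(A^{ij}-A^{ji})$. Since $b^{jki}$ is skew in $j,k$, this gives (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
As in the constructions of elastic bodies in \cite{ABS,AS}, we solve the harmonically reduced equations modulo the total forces, and then make these forces vanish.

Let $T_\pm$ be the operators of Lemma~\ref{lem:div} for $K'_\pm$, averaged over the reflection group. Let $\vartheta_\pm$ be radial bump functions of integral one supported in $K'_\pm$. The unknowns are $h$, $U$, and symmetric matrices $\pi_\pm$ supported in $K_\pm$. They determine a stress $P$ and a vector field $f$ by
\[
 \sqrt{\det h}\,P^{ij}=\pi^{ij}:=\e(P_++P_-)^{ij}+\pi_+^{ij}+\pi_-^{ij},\qquad
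 f^i=-\Gamma^i_{jk}\pi^{jk}-\kappa\e\sigma^t\sqrt{\det h}\,\nabla^iU ,
\]
where $\Gamma^i_{jk}$ are the Christoffel symbols of $h$. Let $f_\pm$ be the part of $f$ supported in $K_\pm$, and let $\lambda_\pm=\int f_\pm\cdot e_n$. With $Z$ as in \eqref{eq:gauge}, consider the system
\begin{equation}\label{eq:system}
\begin{split}
 \Ric_h+\tfrac12\mathcal L_Zh-\kappa\,dU\otimes dU&=P-\frac{\tr_hP}{n-2}\,h,\\
 \Delta_hU&=\e\sigma^t,\\
 \pi_\pm&=T_\pm(f_\pm-\lambda_\pm\vartheta_\pm e_n).
\end{split}
\end{equation}
Let $q=n-\frac94$. Since $0<q<n-2$, the operator $\Delta_e:C^{2,\alpha}_{-q}\to C^{0,\alpha}_{-q-2}$ is invertible. In view of \eqref{eq:reduced}, the contraction principle gives, for small $\e$ and all $t\in[t_0,t_1]$, a reflection invariant solution with $(h-\delta,U)\in C^{2,\alpha}_{-q}$ and $\pi_\pm\in C^{1,\alpha}$. It depends continuously on $t$, and in these spaces
\begin{equation}\label{eq:expansion}
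 h=\delta-2\e\cN(S_++S_-)+O(\e^2),\qquad U=\e\cN\sigma^t+O(\e^2),\qquad\pi_\pm=O(\e^2).
\end{equation}
By elliptic regularity and Lemma~\ref{lem:div}(3), the solution is smooth and all its derivatives decay at the corresponding rates.

We insert \eqref{eq:expansion} into the definition of $\lambda_+$ and use $\dv_eP_+=0$. The self-interaction terms vanish because $\p_z\cN$ is skew-adjoint. This leaves
\[
 \lambda_+=-\e^2\Phi(t)+O(\e^3).
\]
By \eqref{eq:sign}, for each small $\e$ there is $t\in(t_0,t_1)$ with $\lambda_+=0$. We fix such a $t$.

By the reflection symmetry and the definition of $\lambda_\pm$, the fields $f_\pm-\lambda_\pm\vartheta_\pm e_n$ are orthogonal to all Killing fields. Lemma~\ref{lem:div}(1) therefore gives
\[
 \sqrt{\det h}\,\big(\dv_hP+\kappa\e\sigma^t\nabla U\big)=\dv_e\pi-f=-\lambda_-\vartheta_-e_n .
\]
Applying the Bianchi identity to \eqref{eq:system}, we obtain
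\begin{equation}\label{eq:Z}
 \Delta_hZ+\Ric_h(Z)=-2\lambda_-\vartheta_-e_n/\sqrt{\det h}.
\end{equation}
The operator on the left is a small perturbation of $\Delta_e$, so $\|Z\|_{C^{2,\alpha}_{-q}}\le C|\lambda_-|$. The left side thus differs from $\Delta_eZ$ by at most $C\e|\lambda_-|(1+|y|)^{-2q-2}$, which is integrable. Moreover, $\p Z=O(|y|^{-q-2})$ by \eqref{eq:gauge}, and $q>n-3$, so $\int\Delta_eZ=0$. Integrating \eqref{eq:Z} gives $|\lambda_-|\le C\e|\lambda_-|$. Hence $\lambda_-=0$ and $Z=0$.

It follows that $V_\e=e^U$ and $g_\e=e^{-2U/(n-2)}h$ define a static system with source $\e\sigma^t$ and stress $P$, in which the standard coordinates are harmonic. Statement (3) follows from \eqref{eq:expansion} and from the fact that the mass is a dimensional constant times $\int\e\sigma^t\,dv_h$.

It remains to check the energy conditions up to the surface of the balls. We claim that
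\begin{equation}\label{eq:edge}
 |\pi_\pm|\le C\e^2\chi_\pm .
\end{equation}
This is clear on $K'_\pm$. For $r$ at least the radius of $K'_\pm$, let $p(r)$ be the supremum of $|\pi_\pm|$ over the points at distance at least $r$ from the center. By Lemma~\ref{lem:div}(2) and (3), the part of $f_\pm-\lambda_\pm\vartheta_\pm e_n$ within distance $r$ does not contribute to $\pi_\pm$ at these points. The $L^\infty$ bound for $T_\pm$ then gives $p(r)\le C\e\,p(r)+C\e^2\chi_\pm(r)$, which proves \eqref{eq:edge}.

Let $\rho=\kappa\e\sigma^t-\tr_hP/(n-2)$. By \eqref{eq:lindec}, \eqref{eq:expansion} and \eqref{eq:edge},
\[
 \rho-|P|_h\ge(\kappa t_0\e-C\e^2)(\chi_++\chi_-).
\]
So the dominant energy condition holds for small $\e$, and the matter fills both balls. If $n\ge4$, then $\sigma^t\ge0$, and the strong energy condition holds as well.
\end{proof}

\appendix
\section{Asymptotically flat static systems}\label{app:systems}

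Let $M$ be a connected $n$-manifold with compact, possibly empty, boundary. Let $g$ be a Riemannian metric and $V$ a function, both smooth up to the boundary. We call $(M,g,V)$ an \emph{asymptotically flat static system} if:
\begin{enumerate}
\item $V>0$ in the interior, while $V=0$ and $dV\ne0$ on $\p M$;
\item the complement of a compact set has a chart $y$ onto the exterior of a ball in $\R^n$, in which $g-\delta$ and $V-1$ are $O_\infty(|y|^{-q})$ for some $q>\frac{n-2}2$;
\item the Ricci tensor of $-V^2dt^2+g$ vanishes outside a compact subset of $M$.
\end{enumerate}
Here $O_k$ means that each derivative up to order $k$ gains a factor $|y|^{-1}$. When $n=3$ we may take $q<1$. The \emph{support of the matter} is the support of the Ricci tensor in (3). The components of $\p M$ represent horizons.

Near infinity $V$ is a bounded static potential, and $V=1-m|y|^{2-n}+o(|y|^{2-n})$, where $m$ is the ADM mass; see \cite[Appendix B]{HMM}. Equivalently, the flux of $V$ at infinity is $(n-2)|\mathbb S^{n-1}|\,m$.

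A \emph{harmonic coordinate map} is a map $x\in C^1(M,\R^n)$ with $\dv_g(V\nabla^gx^i)=0$ in the interior and $x-y=O_\infty(|y|^{1-q})$. Its components are time-independent solutions of the spacetime wave equation. In dimension three such a map is constructed as in \cite{Ba}. A boundary causes no difficulty. The equation lifts to a uniformly elliptic one with Lipschitz coefficients on the manifold obtained from $M\times\mathbb S^1$ by collapsing the circles over $\p M$, so its weak solutions are $C^1$. Theorem~\ref{thm:main} holds for every such map.

The \emph{strong energy condition} requires the spacetime Ricci tensor to be nonnegative on timelike vectors. For a static spacetime, the \emph{dominant energy condition} requires the energy density to be at least the absolute value of each principal stress.

\section{The static equations}\label{app:equations}

Write the spacetime metric as $-e^{2U}dt^2+e^{-2U/(n-2)}h$. With $\kappa=\frac{n-1}{n-2}$, set
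\[
 \sigma=\Delta_hU,\qquad S=\Ric_h-\kappa\,dU\otimes dU,\qquad P=S-\tfrac12(\tr_hS)h,\qquad\rho=\kappa\sigma-\frac{\tr_hP}{n-2}.
\]
Up to the positive factor $e^{2U/(n-2)}$, the temporal and spatial parts of the spacetime Ricci tensor in an orthonormal frame are $\sigma$ and $S+\frac\sigma{n-2}h$. Those of the Einstein tensor are $\rho$ and $P$. Thus the strong energy condition is equivalent to $\sigma\ge0$ together with $S+\kappa\sigma h=P+\rho h\ge0$, and the dominant energy condition is $\rho\ge|P|_h$. The contracted Bianchi identity is
\begin{equation}\label{eq:bianchi}
 \dv_hP=-\kappa\sigma\,dU .
\end{equation}
The equation $\dv_g(V\nabla^gu)=0$ is equivalent to $\Delta_hu=0$.

In any chart $y$, let $G=h^{-1}$ and define the \emph{gauge vector field}
\begin{equation}\label{eq:gauge}
 Z^j=\Delta_hy^j=\p_iG^{ij}-\tfrac12G^{ij}\p_i\log\det G .
\end{equation}
The Bochner formula for the coordinate functions gives
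\begin{equation}\label{eq:reduced}
 G^{ab}\p_a\p_bG^{ij}=2Q^{ij}+2\Ric_h^{ij}+(\mathcal L_Zh)^{ij},\qquad Q^{ij}=G^{ac}G^{bd}\Gamma^i_{ab}\Gamma^j_{cd}.
\end{equation}
For $n=3$, the vacuum equations in a harmonic chart therefore take the reduced form
\begin{equation}\label{eq:vacuum}
 G:\p^2U=0,\qquad G:\p^2G^{ij}=F^{ij},\qquad\text{where } F^{ij}=2Q^{ij}+4G^{ia}G^{jb}\p_aU\p_bU .
\end{equation}
The Christoffel symbols determine $\p G$ linearly. Hence $\tr F\ge c|\p G|^2$ for a universal $c>0$ whenever $|G-\delta|\le\frac12$.

Finally, suppose that hypersurfaces in $(M,g)$ move with velocity $V\nu$, where $\nu$ is the unit normal. These are the parallel hypersurfaces of $V^{-2}g$. Their mean curvature $H=\dv_g\nu$ and second fundamental form $A$ satisfy
\begin{equation}\label{eq:monotone}
 \frac{\p}{\p t}\Big(\frac HV\Big)=-|A|^2-\Big(\Ric_g-\frac{\nabla_g^2V}V+\frac{\Delta_gV}V\,g\Big)(\nu,\nu);
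\end{equation}
see \cite{Ga} and \cite{Br}. The last bracket is the spacetime Ricci curvature in the null direction $V^{-1}\p_t+\nu$. So $H/V$ is nonincreasing under the strong energy condition.

\end{document}
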